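\documentclass{amsart}
\usepackage{amssymb}

\title[Degree bounds for generating invariants]{Degree bounds for generating invariants:\\ matrices and finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exa}{Example}

\newcommand{\name}[1]{\textsc{#1\/}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\mm}{{\mathfrak m}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\phi}{\varphi}

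\begin{document}

\begin{abstract}
In characteristic zero, let $d(n)$ be the least number $d$ such that the invariants of any number of $n\times n$ matrices are generated in degree $\leq d$. It is also the least $d$ such that the identity $x^{n}=0$ implies $x_{1}\cdots x_{d}=0$ in associative algebras. Razmyslov's bound $d(n)\leq n^{2}$ from 1974 has so far been lowered only by an additive constant. We show that it is not asymptotically sharp: $d(n)\leq (4n^{2}-2)/5$ for $n\geq 3$, and $d(n)<0.71\,(n+1)^{2}$ for all $n$. The proof compares a symmetric group with the stabilizer of a point.

For a finite group $G$, a subgroup $H$ and a $G$-module $V$ over any field, we also show that $\beta(G,V)\leq \dim V\cdot[G:H]\cdot\beta(H,V)$. This answers a question of Heged\H{u}s, Mar\'oti and Pyber.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a field, $G$ a linear algebraic group over $K$ and $V$ a finite dimensional $G$-module. We write $\OOO(V)$ for the symmetric algebra of $V^{*}$ and $\OOO(V)^{G}$ for its graded subalgebra of invariants.

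\begin{defn}
The number $\beta(G,V)$ is the least $d$ such that $\OOO(V)^{G}$ is generated by elements of degree $\leq d$. If $K$ has characteristic zero, we put
$$
d(n):=\sup_{m\geq 1}\beta(\GL_{n},M_{n}^{m}),
$$
where $\GL_{n}$ acts on $m$-tuples of $n\times n$ matrices by simultaneous conjugation.
\end{defn}

The number $d(n)$ has a second meaning. It is the {\it Nagata--Higman index}, i.e. the least $d$ such that every associative $K$-algebra with the identity $x^{n}=0$ satisfies $x_{1}x_{2}\cdots x_{d}=0$ (\name{Razmyslov} \cite{Ra}, \name{Procesi} \cite{Pr}, \name{Formanek} \cite{Fo}). By \name{Kuzmin} \cite{Ku} and \name{Razmyslov} \cite{Ra},
$$
\tfrac12 n(n+1)\leq d(n)\leq n^{2}.
$$
The best general upper bound we know of is the recent estimate $d(n)\leq n^{2}-2$ for $n\geq 3$, due to \name{Goel} \cite{Go}. This leaves open whether $n^{2}$ is asymptotically correct. Our first two theorems show that it is not.

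\begin{thA}
For all $n\geq 3$ we have $d(n)\leq \frac15(4n^{2}-2)$.
\end{thA}

\begin{thB}
For all $n\geq 1$ we have $d(n)\leq \gamma\,(n+1)^{2}$, where
$$
\gamma:=\exp\left(-\int_{0}^{1}\Bigl(\frac1t-\frac{2}{t-\log(1-t)}\Bigr)dt\right)<0.71 .
$$
\end{thB}

Both are proved in section~\ref{matrices.sec}. For large $n$, Theorem~B removes more than half of the gap between the known bounds. It falls short of \name{Kuzmin}'s conjecture that $d(n)=\frac12n(n+1)$, which we do not decide.

Our strategy for Theorem~C below comes from the work of \name{Kohls} and \name{Kraft} \cite{KK} on separating invariants. They compare the degree problem for a group with the same problem for a subgroup, in two ways. To go down, they freeze one argument and pass to its stabilizer, or restrict from an induced module to one of its summands \cite[Corollary~1 and section~3]{KK}. To go up, they apply elementary symmetric functions to the translates of an invariant \cite[Theorem~2]{KK}.

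For Theorems A and B we use an argument resembling the downward step, on the other side of Schur--Weyl duality. A generator of degree $N$ is detected by a linear combination of $N$-cycles in the symmetric group $\Ss_{N}$. Freezing the image of one letter gives combinations of $(N-1)$-cycles in its stabilizer. We show that certain spectral averages can only decrease in this process (section~\ref{stabilizer.sec}, Theorem~\ref{monotone.thm}). This rules out that the Young diagrams involved come close to filling the $n\times n$ square.

The upward step gives a result for finite groups, where the field is arbitrary.

\begin{thC}
Let $G$ be a finite group, $H\subset G$ a subgroup and $V\neq 0$ a $G$-module. Then
$$
\beta(G,V)\leq \dim V\cdot[G:H]\cdot\beta(H,V).
$$
\end{thC}

This was asked by \name{Heged\H{u}s}, \name{Mar\'oti} and \name{Pyber} \cite[Question~3]{HMP}. A slightly sharper form is proved in section~\ref{finite.sec} (Theorem~\ref{finite.thm}).

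\section{Some known results}
The bound $d(n)\leq 2^{n}-1$ is due to \name{Higman} \cite{Hi}. \name{Kuzmin}'s conjecture holds for $n\leq 4$, the case $n=4$ being a computer calculation of \name{Vaughan-Lee} \cite{VL}. Like the bounds in \cite{Ra,Go}, ours are obtained in the group algebra of the symmetric group. We collect here what we need about it.

For a finite set $B$ let $\Ss_{B}$ be its symmetric group, with products read from right to left. We give $\RR\Ss_{B}$ the scalar product for which the permutations are orthonormal, and we let $\RR\Ss_{B}$ act on itself by left multiplication. A Young diagram $\lambda$ with $|B|$ boxes determines a simple module, of dimension $\dim\lambda$, and a central idempotent $e_{\lambda}$. The $e_{\lambda}$ act as mutually orthogonal projections. The box in row $i$ and column $j$ has {\it content\/} $j-i$. In $\sum_{c\in\lambda}$ and $\prod_{c\in\lambda}$, the index $c$ runs through the contents of the boxes of $\lambda$, with multiplicity.

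\begin{defn}
Fix $n\geq 1$. We denote by $I_{B}\subset\RR\Ss_{B}$ the two-sided ideal generated by those $e_{\lambda}$ for which $\lambda$ has at most $n$ rows and at most $n$ columns. An element of $\RR\Ss_{B}$ is called {\it cyclic\/} if it is a linear combination of cycles of length $|B|$.
\end{defn}

The next statement is the dual form of \name{Razmyslov}'s argument. We write $[N]:=\{1,\ldots,N\}$.

\begin{prop}\label{dual.prop}
If $N=d(n)$, then $I_{[N]}$ contains a non-zero cyclic element.
\end{prop}

\begin{proof}
For $\sigma\in\Ss_{N}$ put $t_{\sigma}:=\prod\tr(Y_{i_{1}}\cdots Y_{i_{r}})\in\OOO(M_{n}^{N})$, the product being taken over the cycles $(i_{1}\ldots i_{r})$ of $\sigma$. We use the two fundamental theorems \cite{Pr,Ra}. Matrix invariants are generated by traces of words, and the kernel of the linear map $\sigma\mapsto t_{\sigma}$ on $\QQ\Ss_{N}$ is the ideal $J$ generated by the $e_{\lambda}$ for which $\lambda$ has more than $n$ rows.

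Let $D\subset\QQ\Ss_{N}$ be spanned by the permutations which are not $N$-cycles. If $J+D=\QQ\Ss_{N}$, then $\tr(Y_{1}\cdots Y_{N})$ is a linear combination of products of shorter traces. Substituting words for the $Y_{i}$, the same follows for the trace of any word of length $\geq N$, and so $d(n)<N$. Hence there is a $\phi\neq 0$ orthogonal to $J+D$. It is cyclic, and $e_{\lambda}\phi=0$ if $\lambda$ has more than $n$ rows. The automorphism $\sigma\mapsto\sgn(\sigma)\sigma$ transposes the diagrams and sends $\phi$ to $\pm\phi$. Thus $e_{\lambda}\phi=0$ also if $\lambda$ has more than $n$ columns.
\end{proof}

For $b\in B$ consider the {\it Jucys--Murphy element\/} $X_{b}:=\sum_{j\neq b}(b\,j)\in\RR\Ss_{B}$, which acts as a symmetric operator. Put $B':=B\setminus\{b\}$, so that $\Ss_{B'}$ is the stabilizer of $b$.

\begin{prop}[\name{Young}, \name{Jucys}, \name{Murphy}; see \cite{OV}]\label{JM.prop}
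The restriction of the simple module $\lambda$ to $\Ss_{B'}$ is the direct sum of the simple modules $\mu$ obtained from $\lambda$ by removing one box. On the summand $\mu$, the element $X_{b}$ acts by the content of the removed box.
\end{prop}

Thus $f(X_{b})\in\RR\Ss_{B}$ is defined for every function $f\colon\ZZ\to\RR$, and the central element $Z_{B}(f):=\sum_{\lambda}\bigl(\sum_{c\in\lambda}f(c)\bigr)e_{\lambda}$ satisfies
\begin{equation}\label{Z.eq}
Z_{B}(f)=Z_{B'}(f)+f(X_{b}).
\end{equation}

We also need \name{Kerov}'s formula for the cotransition measure \cite{Ke}, and include its short proof.

\begin{lem}\label{Kerov.lem}
Let $\lambda$ have $N$ boxes and let $z\in\RR\setminus\ZZ$. The central elements $\sum_{b\in[N]}(z-X_{b})^{-1}$ and $\sum_{b\in[N]}X_{b}^{2}$ act on the simple module $\lambda$ by the scalars
$$
z-z\prod_{c\in\lambda}\Bigl(1-\frac{1}{(z-c)^{2}}\Bigr)
\qquad\text{and}\qquad
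3\sum_{c\in\lambda}c^{2}-\binom N2 .
$$
\end{lem}

\begin{proof}
Let $\lambda$ have $r$ rows and put $y_{i}:=\lambda_{i}-i$. Let $\lambda^{(i)}$ arise from $\lambda$ by removing the last box of row $i$, with $\dim\lambda^{(i)}:=0$ if the result is not a diagram. Taking traces and using Proposition~\ref{JM.prop}, we see that the first element acts by
$$
\sum_{i=1}^{r}\frac{N\dim\lambda^{(i)}}{\dim\lambda}\cdot\frac{1}{z-y_{i}} .
$$
The product $F(z):=z\prod_{c\in\lambda}(1-(z-c)^{-2})$ telescopes along the rows to
$$
F(z)=(z+r)\prod_{i=1}^{r}\frac{z-y_{i}-1}{z-y_{i}} .
$$
So the rational function $z-F(z)$, which vanishes at infinity, has at most simple poles, at the $y_{i}$. Its residues are
$$
(y_{i}+r)\prod_{j\neq i}\frac{y_{i}-y_{j}-1}{y_{i}-y_{j}}=\frac{N\dim\lambda^{(i)}}{\dim\lambda},
$$
by the formula $\dim\lambda=N!\prod_{i<j}(y_{i}-y_{j})/\prod_{i}(y_{i}+r)!$ of \name{Frobenius}. This proves the first claim. The second follows by comparing the coefficients of $z^{-3}$ in the expansions at infinity.
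\end{proof}

\section{Restriction to a stabilizer}\label{stabilizer.sec}

Let $N\geq 1$ and let $\phi\in I_{[N]}$ be cyclic with $\|\phi\|=1$. The numbers $\|e_{\lambda}\phi\|^{2}$ form a probability distribution on the diagrams with $N$ boxes inside the $n\times n$ square. We denote the expectation by $\EE$.

\begin{defn}
A function $f\colon\ZZ\to\RR$ is {\it admissible\/} if either $f(x)=x^{2}$, or $f(x)=(z-x)^{-1}$ for a real number $z>n$ which is not an integer.
\end{defn}

The aim of this section is the following monotonicity statement.

\begin{thm}\label{monotone.thm}
For every admissible $f$ there are real numbers $a_{1}\leq a_{2}\leq\cdots\leq a_{N}$ such that
$$
a_{1}+\cdots+a_{N}=\EE\sum_{c\in\lambda}f(c)
\qquad\text{and}\qquad
Na_{N}=\sum_{b\in[N]}\langle\phi,f(X_{b})\phi\rangle .
$$
If $f(x)=x^{2}$ and $N\geq 2$, then in addition $a_{1}=0$ and $a_{2}=1$.
\end{thm}

We first look at a single step. Let $|B|\geq 2$, $b\in B$ and $B'=B\setminus\{b\}$. For $j\in B'$ denote by $X_{j}'$ the Jucys--Murphy element of $j$ in $\RR\Ss_{B'}$. The module induced from $I_{B'}$ is the orthogonal sum
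$$
M:=\RR\Ss_{B}\cdot I_{B'}=I_{B'}\oplus\bigoplus_{j\in B'}(b\,j)\,I_{B'} .
$$

\begin{lem}\label{induced.lem}
The eigenvalues of $X_{b}$ on $M$ lie in $[-n,n]$. Moreover, for $\eta=\sum_{j\in B'}(b\,j)\eta_{j}$ with $\eta_{j}\in\RR\Ss_{B'}$ we have
\begin{equation}\label{compress.eq}
X_{b}\,\eta=\sum_{j\in B'}\eta_{j}+\sum_{j\in B'}(b\,j)X_{j}'\eta_{j}.
\end{equation}
\end{lem}

\begin{proof}
By Frobenius reciprocity and Proposition~\ref{JM.prop}, every diagram occurring in $M$ arises by adding one box to a diagram inside the $n\times n$ square. All its contents lie in $[-n,n]$, which gives the first claim. For distinct $i,j\in B'$ we have $(b\,i)(b\,j)=(b\,j)(j\,i)$. Hence $X_{b}\,(b\,j)=1+(b\,j)X_{j}'$, and \eqref{compress.eq} follows.
\end{proof}

A cyclic element $\psi\in\RR\Ss_{B}$ involves no permutation fixing $b$. Using left and right cosets of the stabilizer, it can be written uniquely as
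$$
\psi=\sum_{j\in B'}(b\,j)\,\psi_{j}=\sum_{j\in B'}\psi^{j}\,(b\,j)
\qquad\text{with }\psi_{j},\psi^{j}\in\RR\Ss_{B'} .
$$
For $\tau\in\Ss_{B'}$, the cycle notation of $(b\,j)\tau$ is obtained from that of $\tau$ by inserting $b$ just before $j$. For $\tau\,(b\,j)$ one inserts $b$ just after $j$. So $\psi_{j}$ is obtained from $\psi$ by keeping the cycles with $b\mapsto j$ and then erasing $b$. In the same way, $\psi^{j}$ comes from the cycles with $j\mapsto b$.

\begin{prop}\label{step.prop}
Let $\psi\in I_{B}$ be cyclic and let $f$ be admissible.
\begin{enumerate}
\item[(a)] All $\psi_{j}$ and $\psi^{j}$ are cyclic elements of $I_{B'}$.
\item[(b)] $\langle\psi,Z_{B}(f)\psi\rangle=\langle\psi,f(X_{b})\psi\rangle+\sum_{j\in B'}\langle\psi^{j},Z_{B'}(f)\psi^{j}\rangle$.
\item[(c)] $\langle\psi,f(X_{b})\psi\rangle\geq\sum_{j\in B'}\langle\psi_{j},f(X_{j}')\psi_{j}\rangle$.
\end{enumerate}
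\end{prop}

\begin{proof}
(a) They are cyclic by the description above. Let $\mu$ be a diagram with $|B'|$ boxes which does not fit into the square. By Proposition~\ref{JM.prop} we have $e_{\mu}e_{\lambda}=0$ for all $\lambda$ inside the square, hence $\psi e_{\mu}=e_{\mu}\psi=0$. Comparing cosets gives $\psi_{j}e_{\mu}=0$ and $e_{\mu}\psi^{j}=0$.

\smallskip
(b) Left multiplication by $Z_{B'}(f)$ preserves the mutually orthogonal subspaces $\RR\Ss_{B'}\,(b\,j)$. Now apply \eqref{Z.eq}.

\smallskip
(c) For $f(x)=x^{2}$, formula \eqref{compress.eq} gives
$$
\|X_{b}\psi\|^{2}=\Bigl\|\sum_{j}\psi_{j}\Bigr\|^{2}+\sum_{j}\|X_{j}'\psi_{j}\|^{2},
$$
which is enough. Let now $f(x)=(z-x)^{-1}$, and denote the right-hand side of (c) by $s$. Put $\eta_{j}:=(z-X_{j}')^{-1}\psi_{j}$ and $\eta:=\sum_{j}(b\,j)\eta_{j}$. By (a), both $\psi$ and $\eta$ belong to $M$. Clearly $\langle\psi,\eta\rangle=s$. Since $\eta$ is orthogonal to $\RR\Ss_{B'}$, formula \eqref{compress.eq} shows that
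$$
\langle\eta,(z-X_{b})\eta\rangle=\sum_{j}\langle\eta_{j},(z-X_{j}')\eta_{j}\rangle=s .
$$
By Lemma~\ref{induced.lem} the operator $L:=z-X_{b}$ is positive definite on $M$. Therefore
$$
0\leq\bigl\langle L^{-1}\psi-\eta,\;L(L^{-1}\psi-\eta)\bigr\rangle=\langle\psi,L^{-1}\psi\rangle-2s+s,
$$
as claimed.
\end{proof}

In view of \eqref{compress.eq}, part (c) is an instance of the inequality of \name{Davis} \cite{Da} for compressions and operator convex functions. Note that (b) and (c) refer to opposite kinds of cosets. They can be combined after summing over all positions on the cycle.

\begin{proof}[Proof of Theorem~\ref{monotone.thm}]
A {\it string\/} of length $r$ is a sequence $w=w_{1}w_{2}\ldots w_{r}$ of distinct elements of $[N]$, where $1\leq r\leq N$. An $N$-cycle {\it contains\/} $w$ if it sends $w_{i}$ to $w_{i+1}$ for all $i<r$. Let $B_{w}$ be the set obtained from $[N]$ by collapsing $w_{1},\ldots,w_{r}$ to a single point, which we also call $w$. Collapsing is a bijection from the $N$-cycles containing $w$ to the cycles of length $N-r+1$ in $\Ss_{B_{w}}$.

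Define the cyclic element $\phi_{w}\in\RR\Ss_{B_{w}}$ by keeping those terms of $\phi$ which contain $w$ and collapsing them. For $r=1$ we have $\phi_{w}=\phi$. Every $N$-cycle contains exactly $N$ strings of each length, so
\begin{equation}\label{mass.eq}
\sum_{|w|=r}\|\phi_{w}\|^{2}=N .
\end{equation}
Let $r<N$, and take $B=B_{w}$, $b=w$ and $\psi=\phi_{w}$ above. Then
\begin{equation}\label{extend.eq}
\psi_{j}=\phi_{wj}\qquad\text{and}\qquad\psi^{j}=\phi_{jw},
\end{equation}
where $B'$ is identified with $B_{wj}$, respectively $B_{jw}$, by taking $j$ as the collapsed point. In particular $\phi_{w}\in I_{B_{w}}$ for all $w$, by induction and Proposition~\ref{step.prop}(a).

For $1\leq k\leq N$ put
$$
A_{k}:=\frac1N\sum_{|w|=N-k+1}\langle\phi_{w},Z_{B_{w}}(f)\phi_{w}\rangle,
\qquad
a_{k}:=\frac1N\sum_{|w|=N-k+1}\langle\phi_{w},f(X_{w})\phi_{w}\rangle .
$$
Here $X_{w}\in\RR\Ss_{B_{w}}$ is the Jucys--Murphy element of the collapsed point. A string of length $r+1$ can be written in exactly one way as $jw$, and in exactly one way as $wj$. Summing parts (b) and (c) of Proposition~\ref{step.prop} over $w$ and using \eqref{extend.eq}, we obtain
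$$
A_{k}=a_{k}+A_{k-1}\qquad\text{and}\qquad a_{k}\geq a_{k-1}\qquad(2\leq k\leq N).
$$
By \eqref{mass.eq} we have $A_{1}=a_{1}=f(0)$. Hence $a_{1}+\cdots+a_{N}=A_{N}=\EE\sum_{c\in\lambda}f(c)$. The formula for $a_{N}$ holds by definition. Finally, for $k=2$ the element $X_{w}$ is a transposition, so $X_{w}^{2}=1$, and \eqref{mass.eq} gives $a_{2}=1$ for $f(x)=x^{2}$.
\end{proof}

\section{Degree bounds for matrix invariants}\label{matrices.sec}

In this section $K$ has characteristic zero and $N:=d(n)$. We fix a cyclic $\phi\in I_{[N]}$ with $\|\phi\|=1$, which exists by Proposition~\ref{dual.prop}.

\begin{proof}[Proof of Theorem~A]
Since $n\geq 3$, we may assume that $N\geq 4$. We apply Theorem~\ref{monotone.thm} to $f(x)=x^{2}$ and write $a:=a_{N}=\frac1N\sum_{j}\|X_{j}\phi\|^{2}$. Together with Lemma~\ref{Kerov.lem} this gives
$$
Na+\binom N2=3\,\EE\sum_{c\in\lambda}c^{2}\leq 3\bigl(1+(N-2)a\bigr).
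$$
Thus $2(N-3)a\geq\binom N2-3=\frac12(N-3)(N+2)$, that is,
\begin{equation}\label{lower.eq}
a\geq\tfrac14(N+2).
\end{equation}

For an upper bound we adjoin a new point $b$ and use Lemma~\ref{induced.lem} with $B'=[N]$. The element $\eta:=\sum_{j\in[N]}(b\,j)\phi$ lies in $M$, and $\|\eta\|^{2}=N$. By \eqref{compress.eq},
$$
N^{2}+Na=\|X_{b}\eta\|^{2}\leq n^{2}\|\eta\|^{2}=n^{2}N .
$$
Hence $n^{2}\geq N+a\geq\frac14(5N+2)$.
\end{proof}

\begin{exa}
For $n=3$, Theorem~A gives the correct value $d(3)=6$. For $n=5,6,7$ we get $d(5)\leq 19$, $d(6)\leq 28$ and $d(7)\leq 38$. For $n\geq 17$, Theorem~B gives the smaller bound.
\end{exa}

\begin{proof}[Proof of Theorem~B]
(a) {\it A differential inequality.} All contents occurring under $\EE$ are $\leq n-1$. For real $z>n$ put
$$
U(z):=\EE\sum_{c\in\lambda}\frac{1}{z-c},\qquad y(z):=\frac{U(z)}{z},\qquad\theta(z):=1-\frac{1}{(z-n+1)^{2}} .
$$
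Then $y>0$ and $0<\theta<1$. For $f(x)=(z-x)^{-1}$, Theorem~\ref{monotone.thm} gives $U(z)\leq Na_{N}$. By Lemma~\ref{Kerov.lem} this means that
$$
1-y(z)\geq\EE\prod_{c\in\lambda}\Bigl(1-\frac{1}{(z-c)^{2}}\Bigr).
$$
By continuity this holds for all $z>n$, including the integers. Each factor is at least $\theta(z)$, so $y<1$. We use the concavity of the logarithm and then the estimate $-\log(1-u)\leq u/(1-u)$ to get
$$
-\log(1-y)\leq\EE\sum_{c\in\lambda}-\log\Bigl(1-\frac{1}{(z-c)^{2}}\Bigr)\leq\frac1\theta\,\EE\sum_{c\in\lambda}\frac{1}{(z-c)^{2}}=-\frac{U'}{\theta}.
$$
Since $U'=y+zy'$, it follows that
\begin{equation}\label{ode.eq}
-zy'=y-U'\geq\theta\cdot\bigl(y-\log(1-y)\bigr)\qquad\text{for all }z>n .
\end{equation}

\smallskip
(b) {\it Integration.} The substitution $u=1/(z-n+1)$ gives
$$
\int_{n}^{\infty}\frac{1-\theta(z)}{z}\,dz=\int_{0}^{1}\frac{u\,du}{(n-1)u+1}\leq\frac{1}{n+1}\leq\log\frac{n+1}{n},
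$$
because the second integrand is concave and equals $1/(n+1)$ at $u=\frac12$. By \eqref{ode.eq} the function $y$ is strictly decreasing, and for $T>n$ we obtain
$$
\int_{y(T)}^{1}\frac{dt}{t-\log(1-t)}\geq\int_{n}^{T}\frac{-y'\,dz}{y-\log(1-y)}\geq\int_{n}^{T}\frac{\theta(z)}{z}\,dz\geq\log\frac{T}{n+1}.
$$
Put $q(t):=\frac1t-\frac{2}{t-\log(1-t)}$. Twice the left-hand side equals $-\log y(T)-\int_{y(T)}^{1}q(t)\,dt$. Hence
$$
T^{2}y(T)\leq(n+1)^{2}\exp\Bigl(-\int_{y(T)}^{1}q(t)\,dt\Bigr).
$$
For $T\to\infty$ we have $T^{2}y(T)=T\,U(T)\to N$ and $y(T)\to 0$. Thus $N\leq\gamma\,(n+1)^{2}$.

\smallskip
(c) {\it The constant.} Write $t-\log(1-t)=2t\,h(t)$, where $h(t)=\sum_{k\geq 0}u_{k}t^{k}$ with $u_{0}=1$ and $u_{k}=1/(2k+2)$ for $k\geq 1$. These coefficients are positive and satisfy $u_{k}^{2}\leq u_{k-1}u_{k+1}$. A theorem of \name{Kaluza} \cite{Ka} then says that $1-1/h(t)=\sum_{k\geq 1}v_{k}t^{k}$ with $0\leq v_{k}\leq u_{k}$. So $q(t)=\sum_{k\geq 1}v_{k}t^{k-1}$ is convex on $[0,1)$. It is also bounded, since $q(t)<1/t$. Its values at $t=\frac18,\frac38,\frac58,\frac78$ exceed $0.263$, $0.299$, $0.354$ and $0.465$. The midpoint rule underestimates the integral of a convex function, so $\int_{0}^{1}q>0.345$ and $\gamma<e^{-0.345}<0.71$.
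\end{proof}

The bounds carry over to other classical actions.

\begin{cor}
Let $(G,V)$ be one of the following:
\begin{enumerate}
\item[(a)] the orthogonal or symplectic subgroup of $\GL_{n}$, acting on $V=M_{n}^{m}$ by conjugation;
\item[(b)] the base change group of a quiver, acting on the representations with a fixed dimension vector of total dimension $n$.
\end{enumerate}
Then $\beta(G,V)<0.71\,(n+1)^{2}$, and $\beta(G,V)\leq\frac15(4n^{2}-2)$ if $n\geq 3$.
\end{cor}

\begin{proof}
In case (a) the invariants are generated by traces of words in the matrices and their adjoints \cite{Pr}. In case (b) they are generated by traces along oriented cycles \cite{LP}. So in both cases there is a linear map $V\to M_{n}^{l}$, for some $l$, which induces a surjection $\OOO(M_{n}^{l})^{\GL_{n}}\to\OOO(V)^{G}$. Hence $\beta(G,V)\leq d(n)$.
\end{proof}

\section{Relative bounds for finite groups}\label{finite.sec}

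Now $K$ is an arbitrary field. The following statement contains Theorem~C.

\begin{thm}\label{finite.thm}
Let $G$ be a finite group, $H\subset G$ a subgroup and $V\neq 0$ a $G$-module. Put $D:=[G:H]\,\beta(H,V)$. Then
$$
\beta(G,V)\leq\max\{D,\ (D-1)\dim V\}.
$$
\end{thm}

For trivial $H$ this is the bound of \name{Symonds} \cite{Sy}. We use the main theorem of that paper: {\it If $R=\OOO(V)^{G}$ and $\mm\subset R$ is the homogeneous maximal ideal, then the local cohomology $H^{i}_{\mm}(R)$ vanishes in all degrees $>-i$.} The construction of \cite[Theorem~2]{KK} (see also \name{Kemper} \cite[Corollary~24]{Kem}) provides invariants of degree $\leq D$ with no common zero except the origin. They need not contain a system of parameters, so we apply a standard Koszul complex argument to all of them at once.

\begin{proof}
Field extensions do not change $\beta$, so let $K$ be algebraically closed. Choose representatives $g_{1}=1,g_{2},\ldots,g_{r}$ of $G/H$, and finitely many homogeneous generators of $\OOO(V)^{H}$ of positive degree $\leq\beta(H,V)$. For each generator $h$ form the $r$ elementary symmetric functions of $g_{1}h,\ldots,g_{r}h$. This gives homogeneous elements of $\mm$ of degree $\leq D$. Denote the non-zero ones by $f_{1},\ldots,f_{s}$.

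If all $f_{i}$ vanish at $v\in V$, then every generator $h$ vanishes at $v$. Hence $v=0$, because $H$ is finite. Since $\OOO(V)$ is integral over $R$, the ideal $(f_{1},\ldots,f_{s})\subset R$ is $\mm$-primary.

Let $C_{\bullet}$ be the Koszul complex of $f_{1},\ldots,f_{s}$ over $R$. Its homology has finite length, and $C_{i}$ is a direct sum of shifted modules $R(-e)$ with $e\leq iD$. Tensor $C_{\bullet}$ with the \v{C}ech complex computing $H^{*}_{\mm}$. Taking Koszul homology first, we see that the total complex has cohomology $Q:=R/(f_{1},\ldots,f_{s})$ in total degree $0$. Taking \v{C}ech cohomology first, we see that $Q$ has a finite graded filtration whose factors are subquotients of the modules $H^{i}_{\mm}(C_{i})$, where $0\leq i\leq\dim V$.

By \name{Symonds}' theorem, $H^{i}_{\mm}(C_{i})$ vanishes in degrees $>i(D-1)$. So $Q$ vanishes in degrees $>(D-1)\dim V$. The $f_{i}$, together with homogeneous lifts of a basis of $Q$, generate the algebra $R$.
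\end{proof}

\begin{exa}
Linear growth in $\dim V$ cannot be avoided. Let $K$ have characteristic $2$, let $|G|=2$ and $H=\{1\}$, and let $V$ be the sum of $m$ copies of the regular representation. Then $D=2$, whereas $\beta(G,V)\geq m=\frac12\dim V$ by \name{Richman} \cite{Ri}.
\end{exa}

Two problems about matrices remain. The first is a weak form of \name{Kuzmin}'s conjecture.

\begin{ques}
Does $d(n)/n^{2}$ tend to $\frac12$?
\end{ques}

\begin{ques}
What is the minimum of $\frac1N\sum_{j}\|X_{j}\phi\|^{2}$ over all cyclic $\phi\in\RR\Ss_{N}$ of norm $1$?
\end{ques}

By \eqref{lower.eq}, whose proof works for every cyclic $\phi$, this minimum is at least $\frac14(N+2)$ for $N\geq 4$. A lower bound $\kappa N$ would give $d(n)\leq n^{2}/(1+\kappa)$, by the proof of Theorem~A.

\end{document}
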